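\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Data-Oblivious List Decoding up to Capacity\\ with a Linear Number of Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct explicit codes of any rate $R$, over an alphabet of constant size, that can be list decoded from a $1-R-\epsilon$ fraction of errors by deterministic Boolean circuits of size $O(n)$. The encoders also have size $O(n)$, the lists have at most $4/\epsilon$ entries, and the construction extends to list recovery. The fastest published decoders for this radius take $n\poly\log n$ time on a random-access machine. Our method builds on Goodrich's approach to data-oblivious algorithms, in which a problem is compacted until a wasteful general method becomes affordable. The main new ingredient is a family of expanders on which a weak regularity partition of any subgraph can be computed by a circuit of linear size.
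\end{abstract}

\section{Introduction}

A decoder for an error-correcting code often has to follow a pattern of memory accesses that is fixed in advance. This is so when it is built in hardware, and when it runs on secret data inside a secure computation. Its cost is then the size of a Boolean circuit. Fast decoders tend to do badly by this measure, because they save time by visiting only the places where work remains, and these places depend on the received word.

The difficulty is greater for \emph{list decoding}, where the noise is so heavy that several messages may explain what was received. Each small part of the word then has several plausible readings, and the decoder must choose among them consistently across the whole word. In this paper we show that a constant number of gates per symbol suffices, even at the largest noise rate that any code can tolerate.

\paragraph{Problem Statement.}
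A code with $2^m$ codewords in $\Sigma^n$ has \emph{rate} $m/(n\log|\Sigma|)$. In the \emph{list recovery} problem we are given a list of $\ell$ symbols for each position. We must output every message whose codeword has its symbol in the list in at least an $\alpha$ fraction of the positions. The case $\ell=1$ is list decoding from a $1-\alpha$ fraction of errors. For a code of rate $R$ the output can be exponentially long if $\alpha<R$. A family of codes is therefore said to achieve \emph{capacity} if it handles $\alpha=R+\epsilon$, for an arbitrarily small constant $\epsilon>0$.

Our circuits are deterministic and have gates of fan-in two, and their size is the number of gates. A circuit is a data-oblivious algorithm that pays for every bit operation. In particular, it cannot do the following at unit cost:
\begin{itemize}
\item follow a pointer, or take the next vertex from a work queue;
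\item operate on a word of $\log n$ bits, or use such a word as an index into a table.
\end{itemize}
A family of codes and circuits is \emph{explicit} if it can be constructed deterministically in time polynomial in $n$. We ask whether capacity can be achieved with encoding and decoding circuits of size $O(n)$, which is the least possible.

\paragraph{Related Prior Results.}
Spielman~\cite{Spi96}, building on expander codes~\cite{Tan81,SS96}, gave asymptotically good codes with encoding circuits of linear size. His unique decoder takes linear time on a random-access machine (RAM), and his decoding circuits have size $O(n\log n)$. The quantum analogue of Wills {\it et al.}~\cite{WLZH26} likewise has a sequential decoder with a linear operation count and a parallel decoder with $O(n\log n)$ gates. Brehm, Ishai and Resch~\cite{BIR26} study the combinatorial list decodability of codes with linear-size encoders.

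Guruswami and Rudra~\cite{GR08} first achieved capacity in polynomial time; see~\cite{KR26} for a survey. Linear time on a RAM was obtained by Guruswami and Indyk~\cite{GI03} at rates far below capacity, and by Hemenway and Wootters~\cite{HW18} for list recovery from erasures. At capacity, tensor codes give time $n^{1+o(1)}$, even deterministically~\cite{HRW17,KRRSS21}, and folded Reed--Solomon codes give time $n\poly\log n$ over large alphabets~\cite{GHKS24}.

The work closest to ours concerns the codes of Alon, Edmonds and Luby (AEL)~\cite{AEL95}. Jeronimo, Mittal, Srivastava and Tulsiani~\cite{JMST25} showed that these achieve capacity with lists of size $O(1/\epsilon)$ over constant alphabets. Srivastava and Tulsiani~\cite{ST25} and Jeronimo and Singh~\cite{JS25} then decoded them in randomized time $n\poly\log n$, using weak regularity decompositions~\cite{FK99,JST21}. More recent work treats space-efficient deterministic decoding~\cite{FRW26} and quantum codes~\cite{GJS26}. None of these results gives a list decoding circuit of linear size, at any constant rate.

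Our starting point lies outside coding theory. Goodrich~\cite{Goo11} obtained data-oblivious algorithms for compaction and selection with linear I/O cost by first shrinking the problem, using probes that do not depend on the data. The remainder is small enough for a general oblivious method with polylogarithmic overhead. This is how he runs the peeling decoder of an invertible Bloom lookup table. His oblivious \emph{failure sweeping} compacts the unfinished subproblems, finishes them, and reverses the compaction.

\paragraph{Our Results.}
We give explicit codes over constant alphabets that achieve capacity for list decoding and list recovery, with encoding and decoding circuits of size $O(n)$ (Theorem~\ref{thm:main}). For list decoding the output has at most $4/\epsilon$ messages. We also obtain binary codes with linear-size list decoders for every error fraction below $1/2$, at rates up to the Zyablov bound (Corollary~\ref{cor:binary}).

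We use the reduction of~\cite{ST25,JS25} from list decoding to two tasks, computing a regularity partition and decoding uniquely. We carry out both by Goodrich's plan of shrinking, solving and expanding. When gates are counted, we do not know how to gain a polylogarithmic factor in a single step. We therefore shrink repeatedly, and each step pays for its overhead out of the savings of the earlier steps.

The main new step is Theorem~\ref{thm:reg}, which computes a regularity partition in linear size. We design an expander that can be contracted piece by piece to a much smaller expander, and we carry a summary of the input subgraph through the contractions. Later contractions run semidefinite programs, on instances so few that their total cost is linear.

For the second task we need a code of high rate with a linear-size unique decoder. We know of no published proof that one exists, so Section~\ref{sec:sparse} supplies one. It runs a peeling decoder with a failure sweep after every round.

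Throughout, $R$, $\epsilon$ and $\ell$ are constants, and the $O$-notation hides very large factors that depend on them. Logarithms are to base 2, $h_2$ is the binary entropy function, and $\poly(t)$ means $(t+2)^{O(1)}$.

\section{Two Families of Expanders}

Unless other weights are given, expectations, densities, inner products and the norm $\|f\|=(\E f^2)^{1/2}$ refer to the uniform distribution. Graphs may have parallel edges. A biregular bipartite graph is a \emph{$\lambda$-expander} if, for a random edge $(u,v)$ and all real functions $f$ and $g$ on the two sides,
\[
|\E f(u)g(v)-\E f\,\E g|\le\lambda\|f\|\,\|g\| .
\]
Equivalently, the function $\bar g$ that averages $g$ over the neighbors of a vertex satisfies $\|\bar g-\E g\|\le\lambda\|g\|$. Hence
\begin{equation}\label{eq:sample}
\Pr_u\bigl(|\bar g(u)-\E g|\ge\tau\bigr)\le\lambda^2\|g\|^2/\tau^2 .
\end{equation}
The first family that we use consists of the Cayley graphs of small-bias sets.

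\begin{lemma}[Alon {\it et al.}~\cite{AGHP92}]\label{lem:bias}
For all integers $m\ge0$ and $b\ge1$, one can construct, in time polynomial in its size, a $4^b$-regular $(m/2^b)$-expander with $2^m$ vertices on each side.
\end{lemma}

The second family is a variant of the graphs of Margulis~\cite{Mar73} and Gabber and Galil~\cite{GG81}. Let $X_k$ be the set of $2\times2$ matrices over $\F_2[z]/(z^k)$, so that $|X_k|=16^k$. Let $\pi:X_k\to X_{k-1}$ be reduction modulo $z^{k-1}$. Given a polynomial $a$ and a pair $u$ of polynomials, all of degree less than $j$, consider the map
\[
\text{row}_1\leftarrow\text{row}_1+a\cdot\text{row}_2+u .
\]
These maps form a group of involutions, $H^1_j$, whose elements we name by the $3j$ coefficients of $a$ and $u$. Define $H^2_j$ by exchanging the roles of the rows, and define $H^3_j$ and $H^4_j$ in the same way for columns. All of these maps act on every $X_k$ and commute with $\pi$. For a fixed point $x$, the point $hx$ is an $\F_2$-affine function of the name of $h$. Let $P_i$ be the orthogonal projection that averages a function over the orbits of $H^i_j$.

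\begin{lemma}\label{lem:mix}
Let $\mu_j=2^{(3-j)/2}$. For all real functions $f,g$ on $X_k$,
\[
|\langle P_1f,P_2g\rangle-\E f\,\E g|\le\mu_j\|f\|\,\|g\| ,
\]
and the same holds for $P_3$ and $P_4$. In particular, joining each $x$ to $h_2h_1x$, for all $h_1\in H_j^1$ and $h_2\in H_j^2$, gives a $\mu_j$-expander.
\end{lemma}
\begin{proof}
The characters of $X_k$ are indexed by pairs $(\phi,\psi)$ of $\F_2$-linear functionals, one for each row. Let $\ord\phi$ be the least $i$ such that $\phi$ is nonzero on $(z^i,0)$ or $(0,z^i)$, with $\ord 0=\infty$. Write $(a\phi)(y)=\phi(ay)$. If $a\neq0$, $\phi\ne0$ and $\deg a\le\ord\phi$, then $\ord(a\phi)=\ord\phi-\deg a$.

Since $P_1f$ is invariant under $H^1_j$, its Fourier transform vanishes unless $\ord\phi\ge j$, and it is constant on each class $\{(\phi,\psi+a\phi):\deg a<j\}$. Let $\Omega_1$ be the set of pairs with $\phi\neq0$ and $j\le\ord\phi\le\ord\psi$. The class of a pair in $\Omega_1$ has $2^j$ members. Only those with $a\in\{0,1\}$ can lie in $\Omega_1$, because $\deg a\ge1$ gives $\ord(\psi+a\phi)<\ord\phi$. So the squared Fourier mass of $P_1f$ on $\Omega_1$ is at most $2^{1-j}\|f\|^2$.

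Symmetrically, the mass of $P_2g$ on the mirror image, $\Omega_2$, is at most $2^{1-j}\|g\|^2$. Every nonzero pair at which both transforms are nonzero lies in $\Omega_1\cup\Omega_2$. Applying the Cauchy--Schwarz inequality on each of the two sets gives the bound. Transposition gives the claim for columns.
\end{proof}

Thus the two row groups together expand, and so do the two column groups. A row group and a column group together have small orbits, because left and right multiplication commute. Commuting actions are used in a similar spirit in~\cite{DELLM22}.

\begin{lemma}\label{lem:orbit}
Let $g$ be the product, in either order, of an element of $H^1_{j_0}$ and an element of $H^2_{j_0}$. Let $i\in\{1,2\}$ and $i'\in\{3,4\}$. Every orbit in $X_k$ of the group generated by $H^i_j$ and $gH^{i'}_jg^{-1}$ lies in an affine $\F_2$-subspace of dimension $O(j+j_0)$.
\end{lemma}
\begin{proof}
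The elements of $H^i_j$ have the form $x\mapsto(I+aN)x+U$, and those of $H_j^{i'}$ have the form $x\mapsto x(I+bN')+U$. Here $N$ and $N'$ are fixed off-diagonal matrix units, and $a$, $b$ and $U$ have degree less than $j$. Write $gx=Gx+V$, where $G$ and $V$ have degree at most $2j_0$. Conjugating a column map by $g$ keeps its linear part and replaces $U$ by $GU+bVN'$, which has degree at most $j+2j_0$.

Let $\mathcal U$ be the span of all matrices $(I+aN)U(I+bN')$ with $\deg a,\deg b<j$ and $\deg U\le j+2j_0$. It has dimension $O(j+j_0)$. As $N^2=N'^2=0$, it is closed under left multiplication by $I+aN$ and right multiplication by $I+bN'$. Hence the maps $x\mapsto(I+aN)x(I+bN')+U$ with $U\in\mathcal U$ form a group that contains our generators. The orbit of $x$ lies in $x+\mathcal U+\mathcal V$, where $\mathcal V$ is spanned by $z^mNx$, $z^mxN'$ and $z^mNxN'$, for $m<2j$.
\end{proof}

\section{Data-Oblivious Sparse Recovery}\label{sec:sparse}

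In this section we recover a sparse vector from a short linear sketch. The sketch is the syndrome of an expander code, and we invert it by peeling. Peeling takes logarithmically many rounds, so we cannot afford to touch every vertex in every round. Instead, we predict where the unfinished vertices will be and keep them in tables of geometrically decreasing size.

\paragraph{The Sketch.}
Fix $\beta\in(0,1)$. Choose an integer $M\ge16$ with $h_2(5/M)\le\beta/64$. Then choose $j_0$ so that $\mu_{j_0}\le1/(16M)$ and $d=2^{6j_0}\ge32/\beta$. Let $\Gamma$ be the list of the $d$ maps $h_2h_1$ with $h_i\in H^i_{j_0}$.

Form a graph on $X_k$ with an edge from $x$ to $gx$ for each $x\in X_k$ and $g\in\Gamma$. A vertex has $2d$ \emph{ports}, one for each outgoing and each incoming edge. Let $\Av f(v)$ be the average of $f$ over the far ends of the ports of $v$. Then $\Av=(P_1P_2+P_2P_1)/2$, so
\[
\|\Av f-\E f\|\le\|f\|/(16M)\qquad\text{and}\qquad\Av(f\circ\pi)=(\Av f)\circ\pi .
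\]

By the Gilbert--Varshamov bound there is a binary matrix with $2d$ columns and at most $\beta d/16$ rows, such that every nonzero vector in its kernel has density at least $5/M$. Given a vector $e$ with one bit per edge, the \emph{syndrome} of a vertex is this matrix applied to the bits at its ports. The sketch of $e$ is the list of all syndromes.

We assume that $e$ has at most $16^k/(8M)$ ones. The set $W$ of endpoints of the corresponding edges then has density at most $1/(4M)$.

\paragraph{Thinning.}
For a function $f$ from $X_k$ to the nonnegative integers, define $\Theta f$ on $X_{k-1}$ by
\[
\Theta f(y)=\max_{\pi(x)=y}\lfloor M\Av f(x)\rfloor .
\]

\begin{lemma}\label{lem:thin}
If $\|f\|^2\le1/(2M)$, then $\|\lfloor M\Av f\rfloor\|\le\|f\|/8$ and $\|\Theta f\|\le\|f\|/2$.
\end{lemma}
\begin{proof}
Since $f$ is integer valued, $M\,\E f\le M\|f\|^2\le1/2$. Wherever $\lfloor M\Av f\rfloor$ is nonzero it is at least 1, and hence at most $2M(\Av f-\E f)$. This gives the first bound. Taking maxima over fibers of 16 points multiplies the norm by at most 4.
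\end{proof}

If $f$ is an indicator function, then $\Theta^tf$ has $16^{k-t}$ values, each at most $M^t$. So the whole sequence $f,\Theta f,\ldots,\Theta^kf$ is computed by a circuit of size $O(16^k)$. Under the hypothesis of the lemma $\Theta^kf=0$, since it is a single integer of absolute value less than 1.

\paragraph{Locating the Errors.}
As in Viderman's decoder~\cite{Vid13}, we first find a small superset of $W$. Let $F_0$ be the indicator of the vertices with nonzero syndrome, all of which lie in $W$. Let $F_t=(\Theta^tF_0)\circ\pi^t$ for $t\le k$, and $F_t=0$ for $t>k$. Let $S_0$ be the union of the supports of the $F_t$. We compute $S_0$ with $O(16^k)$ gates by accumulating the union from the smallest level to the largest.

\begin{lemma}\label{lem:locate}
The set $S_0$ contains $W$ and has density at most $1/(3M)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:thin}, the support of $F_t$ has density at most $\|F_t\|^2\le4^{-t}/(4M)$. Summing over $t$ gives the density bound.

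Let $F=\sum_t2^{-t}F_t$. Since $M\Av F_t\le F_{t+1}+1$, we have $M\Av F\le2F+2$. Let $Z=\{v:F(v)\ge1\}$, which is a subset of $S_0$, and let $W'=W\setminus Z$. A vertex $v\in W'$ has zero syndrome and a nonzero bit at some port, so $\Av\one_W(v)\ge5/M$. It also has $\Av\one_Z(v)\le\Av F(v)<4/M$. Hence $\Av\one_{W'}(v)>1/M$. Thus $\one_{W'}\le\lfloor M\Av\one_{W'}\rfloor$, and Lemma~\ref{lem:thin} forces $W'$ to be empty.
\end{proof}

\paragraph{Peeling.}
Define
\[
S_{t+1}=\{v\in S_t:\Av\one_{S_t}(v)\ge5/M\} .
\]
Call an edge \emph{open} at time $t$ if both of its ends are in $S_t$. Let $e_t$ equal $e$ on the open edges and zero elsewhere, so that $e_0=e$ by Lemma~\ref{lem:locate}. The \emph{state} of a vertex of $S_t$ is its syndrome with respect to $e_t$.

Round $t$ consists of two exchanges between neighbors. In the first, each vertex of $S_t$ learns which of its ports are open. A vertex of $S_t\setminus S_{t+1}$ has less than a $5/M$ fraction of its ports open, so its state determines $e_t$ at all of its ports. It records these $2d$ bits as its \emph{result}. In the second exchange it reports them to its neighbors, and the vertices of $S_{t+1}$ update their states. Vertices outside $S_0$ have result zero.

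The sets $S_t$ can be predicted cheaply. Let $Y_t\subseteq X_{k-t}$ be the support of $\Theta^t\one_{S_0}$. Induction gives $\one_{S_t}\le(\Theta^t\one_{S_0})\circ\pi^t$. With Lemmas~\ref{lem:thin} and~\ref{lem:locate}, this shows that
\begin{equation}\label{eq:predict}
S_t\subseteq\pi^{-t}(Y_t)\qquad\text{and}\qquad Y_t\text{ has density at most }4^{-t}/32 .
\end{equation}
In particular, $S_k$ is empty. The value of $e$ on an edge is therefore the OR of the two result bits recorded for that edge.

\paragraph{Two-Choice Compaction.}
We treat orbits as hash buckets and give each point a choice of two.

\begin{lemma}\label{lem:split}
Let $j=2t+13$. There is a circuit of size $16^m\poly(t)$ that splits any $Y\subseteq X_m$ of density at most $4^{-t}/32$ into two sets, $Y^1$ and $Y^2$, such that $Y^i$ has density at most $2^{-t}$ in every orbit of $H^i_j$. The same holds for the groups $H_j^3$ and $H_j^4$.
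\end{lemma}
\begin{proof}
If $m=0$, then $Y$ is empty. Otherwise let $\omega$ be the density of $Y$, and let $Z_i$ be the union of the $H^i_j$-orbits in which $Y$ has density more than $2^{-t}$. Each $Z_i$ has density at most $2^t\omega$. By Lemma~\ref{lem:mix}, the density of $Z_1\cap Z_2$ is at most
\[
4^t\omega^2+2^{-t-5}\cdot2^t\omega\le\omega/16 .
\]
So $Y'=\pi(Y\cap Z_1\cap Z_2)$ has density at most $\omega$, and we split it recursively. A point of $Y$ outside $Z_1$ goes to $Y^1$, and a point of $Y$ in $Z_1\setminus Z_2$ goes to $Y^2$. Every other point of $Y$ follows its image under $\pi$.

An $H^i_j$-orbit outside $Z_i$ satisfies the bound by definition. In an orbit $C\subseteq Z_i$, every point of $Y^i$ projects into the $i$th part of $Y'$. Since $\pi$ maps the uniform distribution on $C$ to the uniform distribution on the orbit $\pi(C)$, the bound follows by induction. An orbit has at most $2^{3j}$ points, so the counting costs $\poly(t)$ gates per point, and the levels form a geometric sum.
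\end{proof}

\paragraph{Tables.}
For each $t$ we build a \emph{row table} and a \emph{column table}, with $j=2t+13$. A \emph{slot} of a row table has a type $i\in\{1,2\}$ and an \emph{anchor} $x\in X_k$, both fixed when the circuit is constructed. At run time the slot is either empty or carries the name of some $h\in H^i_j$, together with $O(1)$ bits of data. In the latter case we say that it \emph{holds} the point $hx$. Column tables are the same, with $i\in\{3,4\}$. A slot thus identifies its point with $O(t+1)$ bits, rather than $\Theta(k)$.

To build a table, split $Y_t$ by Lemma~\ref{lem:split}. For each type $i$ and each $H_j^i$-orbit $C\subseteq X_{k-t}$, fix a point $x_C\in C$. For each $y\in C$, fix an element $h_y\in H^i_j$ with $h_yx_C=y$. Use Batcher's sorting network~\cite{Bat68} to move the names $h_y$, for $y\in C\cap Y_t^i$, into $\lfloor2^{-t}|C|\rfloor$ registers. For each register and each $x\in\pi^{-t}(x_C)$, create a slot with anchor $x$ that reads its name from that register.

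The map $h_y$ takes the fiber over $x_C$ bijectively to the fiber over $y$. So the table holds each point of $\pi^{-t}(Y_t)$ exactly once, and holds no other point. It has at most $2\cdot16^k/2^t$ slots, at most $2^{3j+1}$ of which share an anchor. Computing its names takes $16^{k-t}\poly(t)$ gates.

\begin{lemma}\label{lem:lookup}
Take a column table and a row table, each with index $t$ or $t+1$. Let $g$ be the identity, a member of $\Gamma$, or the inverse of a member of $\Gamma$. There is a circuit of size $16^k2^{-t}\poly(t)$ that, for all $v$ at once, exchanges data between the column slot holding $v$ and the row slot holding $gv$. Slots without a partner learn that they have none.
\end{lemma}
\begin{proof}
We treat the four pairs of types $(i,i')$ separately. Let $J$ be the group of Lemma~\ref{lem:orbit}, for $j=2t+15$. The \emph{target} of a row slot is the point that it holds, which lies in the $J$-orbit of its anchor. The target of a column slot holding $hx$ is $ghx=(ghg^{-1})gx$, which lies in the $J$-orbit of $gx$. So the orbit of each slot's target is known when the circuit is constructed, and we group the slots by these orbits.

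By Lemma~\ref{lem:orbit}, a group has $2^{O(t+1)}$ slots, and some $O(t+1)$ fixed bit positions distinguish the points of its orbit. For each slot, these bits of its target are affine functions of the name that it carries, so they cost $\poly(t)$ gates. Sort each group on this key with Batcher's network, placing empty slots last. Partners are now adjacent, because each table holds a point at most once. Let them exchange data, and then run the network backwards with the same switch settings. The cost is $\poly(t)$ gates per slot.
\end{proof}

\paragraph{Repeated Failure Sweeping.}
We now run the peeling algorithm. At the start of round $t$, column table $t$ stores the states of the vertices of $S_t$, and its other slots are marked inactive. This is possible by~\eqref{eq:predict}. For an exchange between neighbors, we copy the data to row table $t$ and apply Lemma~\ref{lem:lookup} once for each port. A vertex that is absent from the table is not in $S_t$.

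After the round, the vertices of $S_{t+1}$ are those that have failed to finish. We sweep their states into row table $t+1$, and from there into column table $t+1$. After the last round we reverse the sweeps. For $t=k-1,\ldots,0$, the results of the vertices of $S_{t+1}$ are copied back to column table $t$, where they join the results found in round $t$. Data enter and leave column table 0 by direct wiring, since each of its slots can hold only $O(1)$ different points.

The total size is $\sum_t16^k2^{-t}\poly(t)=O(16^k)$. A vector of length $n\ge d$ can be padded with zeros to a length $d\cdot16^k\le16n$, and its sketch then has at most $\beta n$ bits. We take $\delta=1/(8dM)$. For $n<d$ there is nothing to recover, as $\delta n<1$. This proves the following.

\begin{theorem}\label{thm:sketch}
For every $\beta\in(0,1)$ there is a $\delta>0$ such that, for every $n$, there is an explicit linear map $\sigma$ from $n$ bits to at most $\beta n$ bits with the following property. Circuits of size $O(n)$ compute $\sigma$, and recover $e$ from $\sigma(e)$ whenever $e$ has at most $\delta n$ ones.
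\end{theorem}

Spielman's recursion turns this sketch into a code. The details are in Appendix~\ref{app:outer}.

\begin{corollary}\label{cor:outer}
For every $\epsilon\in(0,1/2)$ there is a $\delta>0$ such that, for all large $N$, there is an explicit binary code of length $N$ and rate at least $1-\epsilon$ that can be encoded, and decoded from any $\delta N$ errors, by circuits of size $O(N)$.
\end{corollary}

\section{Data-Oblivious Regularity Partitions}\label{sec:reg}

Suppose that we are given a subset $F$ of the edges of a fixed bipartite expander with sides $A$ and $B$. For $u\in A$ and $S\subseteq B$, let $\deg_F(u,S)$ be the fraction of the edges at $u$ that lie in $F$ and end in $S$. We want to give the vertices of $A$ a constant number of labels so that, for \emph{every} $S$, the label of $u$ nearly determines $\deg_F(u,S)$ for most $u$. Such labels exist by the weak regularity lemma. The usual way to find them quickly relies on power iteration, which makes logarithmically many passes over the graph. We will instead make one pass over each graph in a rapidly shrinking sequence.

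\paragraph{Compressing One Piece.}
We first state the general method that we apply to small instances. It is a sparse form of the lemma of Frieze and Kannan~\cite{FK99}, with a boosting proof in the style of~\cite{TTV09,JST21}. It uses the following theorem of Alon and Naor~\cite{AN06}. There are an absolute constant $c_0\in(0,1)$ and a deterministic polynomial-time algorithm that, given a rational matrix $(a_{xy})$, finds sign vectors $f$ and $g$ for which $\sum a_{xy}f(x)g(y)$ is at least $c_0$ times its maximum over all sign vectors.

\begin{lemma}\label{lem:piece}
There is an absolute constant $C$ with the following property. Let $0<\zeta<1$, and let $I$ and $J$ be finite probability spaces with rational weights. Let $W$ and $K$ be rational matrices on $I\times J$ such that $0\le W\le K$ and
\[
|\E\,K(x,y)f(x)g(y)-\E f\,\E g|\le2^{-C/\zeta^2}\|f\|\,\|g\|\quad\text{for all }f,g ,
\]
where $x\in I$ and $y\in J$ are independent. In deterministic time polynomial in the input length and $1/\zeta$, we can label $I$ and $J$ with at most $2^{C/\zeta^2}$ labels each, and find a matrix $h$ with entries in $[0,1]$, such that $h(x,y)$ depends only on the labels of $x$ and $y$ and
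\[
|\E\,(W-h)(x,y)f(x)g(y)|\le\zeta\quad\text{whenever }|f|,|g|\le1 .
\]
The entries of $h$ are multiples of $\eta=1/\lceil1/(c_0\zeta)\rceil$.
\end{lemma}
\begin{proof}
Start with $h_0=0$. In step $t$, apply the Alon--Naor algorithm to $W-h_t$, with each entry multiplied by its probability. This gives signs $f_t$ and $g_t$; put $\phi_t(x,y)=f_t(x)g_t(y)$. If $\E(W-h_t)\phi_t<\eta$, we stop with $h=h_t$, and the required bound holds because $\eta\le c_0\zeta$. Otherwise let $h_{t+1}$ be $h_t+\eta\phi_t$, truncated entrywise to $[0,1]$. The label of a row or column is the sequence of signs that it has received in the updates.

Suppose that $T=2/\eta^2$ updates occur. Let $\Phi=\sum_{t<T}\phi_t$, let $\Phi_+=\max(\Phi,0)$, and let $b$ be the indicator of $\Phi>0$. Entrywise,
\[
(h_{t+1}-b)^2\le(h_t-b)^2+2\eta\phi_t(h_t-b)+\eta^2 .
\]
Summing over $t$ gives
\[
\Phi_+-\sum_{t<T}h_t\phi_t\le\frac1{2\eta}+\frac{\eta T}2=\frac{3\eta T}4 .
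\]
The matrix $\Phi_+$ is a sum of at most $2^T$ products $f(x)g(y)$ with $|f|\le1$ and $|g|\le T$, one for each row label. With $\lambda=2^{-C/\zeta^2}$, we therefore have
\[
\E\,W\Phi\le\E\,K\Phi_+\le\E\,\Phi_++\lambda T2^T .
\]
It follows that
\[
\eta T\le\sum_{t<T}\E(W-h_t)\phi_t\le\lambda T2^T+3\eta T/4 .
\]
Since $T=O(1/\zeta^2)$, a large enough $C$ makes $\lambda<\eta2^{-T}/4$, which is a contradiction. So there are fewer than $T$ updates, and at most $2^T\le2^{C/\zeta^2}$ labels.
\end{proof}

\paragraph{The Graph.}
Our expander is built by splitting vertices, alternately on the two sides. The operation is related to the replacement and zig-zag products~\cite{RVW02}. Fix $\gamma\in(0,1)$ and a large integer $a$, and let
\[
D_i=4^{a(i+1)^4},\qquad\lambda_i=2^{-a(i+1)^4/2},\qquad\gamma_i=\frac{\gamma}{4(i+1)^2} .
\]
If $a$ is large enough in terms of $\gamma$, then the following hold for all $i\ge0$:
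\begin{itemize}
\item Lemma~\ref{lem:bias} gives a $D_i$-regular $\lambda_i$-expander whose side size is any power of two up to $D_{i+1}D_{i+2}$;
\item $\lambda_i\le2^{-C/\gamma_i^2}$ and $2^{C/\gamma_i^2}\le D_i$;
\item $\sum_i\lambda_i\le\gamma$.
\end{itemize}

Let $n$ be a power of two, and let $L\ge1$ be the largest index with $D_0\cdots D_L\le nD_0D_1$. We define biregular graphs $G_i=(A_i,B_i,E_i)$ for $i=L,\ldots,0$. Vertices of $A_i$ will have degree $D_i$, and vertices of $B_i$ will have a degree $b_i\le D_iD_{i+1}$ that is a power of two. The graph $G_L$ is a $D_L$-regular $\lambda_L$-expander with $nD_0D_1/(D_0\cdots D_L)<D_{L+1}$ vertices on each side.

Given $G_{i+1}$, let
\[
A_i=E_{i+1}\qquad\text{and}\qquad B_i=A_{i+1} .
\]
For each $w\in B_{i+1}$, take a $D_i$-regular $\lambda_i$-expander, called the \emph{piece} at $w$, both of whose sides are copies of the set of $b_{i+1}$ edges at $w$. For each edge $(u,e')$ of the piece, put an edge in $G_i$ from $u\in A_i$ to the endpoint of $e'$ in $A_{i+1}$. Then $b_i=D_iD_{i+1}$ and $|E_i|=D_i|E_{i+1}|$. The graph that we want is $G_0$. It has $|B_0|=n$, and its degrees are the constants $D_0$ and $D_0D_1$.

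\begin{lemma}\label{lem:expand}
The graph $G_0$ is a $\gamma$-expander.
\end{lemma}
\begin{proof}
Let $f$ and $g$ be functions on $A_i$ and $B_i$. For $w\in B_{i+1}$, let $f'(w)$ be the average of $f$ over the edges at $w$, so that $\E f'=\E f$ and $\|f'\|\le\|f\|$. A random edge of $G_i$ is a random edge of a random piece. Apply the expansion of each piece, and then the Cauchy--Schwarz inequality over $w$. This shows that the mean of $fg$ over the edges of $G_i$ is within $\lambda_i\|f\|\,\|g\|$ of the mean of $f'g$ over the edges of $G_{i+1}$. By induction, $G_i$ is a $(\lambda_i+\cdots+\lambda_L)$-expander.
\end{proof}

Each vertex of $G_i$ stands for a \emph{block} of vertices of $G_0$. Blocks at level 0 are single vertices. A vertex of $A_{i+1}=B_i$ keeps its block. The block of $w\in B_{i+1}$ is the union of the blocks of the edges at $w$, viewed as vertices of $A_i$. Thus the blocks of $A_i$ partition one side of $G_0$ into equal parts, and the blocks of $B_i$ do the same for the other side.

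\paragraph{Summaries.}
A \emph{summary at level $i$} assigns each vertex $x$ of $G_0$ a label $\alpha(x)\in[D_i]$, and each edge $e\in E_i$ a table $\theta_e:[D_i]^2\to[0,1]$. For a function $f:A_0\cup B_0\to[-1,1]$, the summary defines the number
\[
Q_i(f)=\E_{e=(u,v)\in E_i}\ \E_{x,y}\ \theta_e(\alpha(x),\alpha(y))\,f(x)f(y) ,
\]
where $x$ and $y$ are independent and uniform in the blocks of $u$ and $v$. The circuit does not store the labels of individual vertices. It stores the tables, and the number of vertices with each label in each block. At level 0 all labels are equal, and $\theta_e$ is 1 if $e\in F$ and 0 otherwise.

To pass from level $i$ to level $i+1$, we do the following for each $w\in B_{i+1}$.
\begin{itemize}
\item The rows are the pairs $(u,p)$, where $u\in A_i$ is an edge at $w$ and $p$ is a label. A random row is obtained by choosing $u$ uniformly and taking the label of a random vertex in its block.
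\item The columns are the pairs $(e',p')$, where $e'$ is an edge at $w$ and $p'$ is a label. A random column is obtained by choosing $e'$ uniformly and taking the label of a random vertex in the block of its endpoint in $A_{i+1}$.
\item The entry of $K$ is $b_{i+1}/D_i$ times the number of edges from $u$ to $e'$ in the piece. The entry of $W$ is $b_{i+1}/D_i$ times the sum of $\theta_e(p,p')$ over those edges $e$.
\end{itemize}
We have $0\le W\le K$. The matrix $K$ ignores the labels, and averaging over labels does not increase norms. So the expansion of the piece gives the hypothesis of Lemma~\ref{lem:piece} with $\zeta=\gamma_i$, and we apply that lemma.

Each vertex in the block of $w$ takes the new label of its row, and we add up the counts accordingly. Labels on the other side of $G_0$ do not change. For an edge $e'$ at $w$, the new table entry $\theta_{e'}(p',p'')$ is the value of $h$ in column $(e',p')$ and any row with new label $p''$. Entries for unused labels are zero.

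\begin{lemma}\label{lem:step}
For every $f$, we have $|Q_{i+1}(f)-Q_i(f)|\le\gamma_i$.
\end{lemma}
\begin{proof}
Fix $w$. Let $f_1$ assign to each row the average of $f$ over the vertices that the row represents, and let $f_2$ do the same for columns. Conditioned on the random edge of $G_i$ lying in the piece at $w$, the expectation defining $Q_i(f)$ is $\E\,Wf_1f_2$. Conditioned on the random edge of $G_{i+1}$ being at $w$, the expectation defining $Q_{i+1}(f)$ is $\E\,hf_1f_2$. These differ by at most $\gamma_i$, and $w$ is uniform in both cases.
\end{proof}

At level $L$ we apply Lemma~\ref{lem:piece} once more, with $\zeta=\gamma/2$, treating all of $G_L$ as one piece. The rows are the pairs of a vertex of $A_L$ and a label, and the columns are the pairs of a vertex of $B_L$ and a label. The matrices $K$ and $W$ are defined as before, with the factor $|A_L|/D_L$. This time we relabel both sides. Every vertex $x$ of $G_0$ now has a final label $\alpha^*(x)$, out of at most $\kappa=2^{4C/\gamma^2}$, a constant. Since $\sum_i\gamma_i<\gamma/2$, we obtain a function $h^*$ of two labels such that, for all $f$,
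\begin{equation}\label{eq:reg}
\Bigl|Q_0(f)-\E_{x\in A_0,\,y\in B_0}\,h^*(\alpha^*(x),\alpha^*(y))f(x)f(y)\Bigr|\le\gamma .
\end{equation}

\paragraph{Expanding Back.}
It remains to tell each vertex its final label. For $i=L,\ldots,0$, we compute for every block at level $i$ a table that maps labels at level $i$ to final labels. A table at level $i$ is the composition of a table at level $i+1$ with the relabeling made in step $i$, if any. At level 0 these tables give $\alpha^*$.

\begin{theorem}\label{thm:reg}
For every $\gamma\in(0,1)$ there is a $\kappa$ such that the following holds, for every sufficiently large constant $a$ and every power of two $n$. There is an explicit $\gamma$-expander $(A,B,E)$, with $|B|=n$ and degrees $D_0$ on $A$ and $D_0D_1$ on $B$. There is also an explicit circuit of size $O(n)$ that, given $F\subseteq E$, assigns one of at most $\kappa$ labels to each vertex of $A$. For every $S\subseteq B$, some function $m(u)$ that depends only on the label of $u$ satisfies
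\[
\E_{u\in A}\,|\deg_F(u,S)-m(u)|\le\gamma .
\]
\end{theorem}
\begin{proof}
We use $G_0$ and the labels $\alpha^*$. Let $m(u)=\E_y\,h^*(\alpha^*(u),\alpha^*(y))\one_S(y)$. Apply~\eqref{eq:reg} to the function $f$ that equals $\one_S$ on $B_0$ and equals the sign of $\deg_F(u,S)-m(u)$ on $A_0$. This gives the stated bound.

For the size, note that each call to Lemma~\ref{lem:piece} in step $i$ involves at most $D_{i+2}^3$ rows and columns. The counts are at most $D_0\cdots D_{i+1}$, so they have at most $D_{i+2}$ bits. A polynomial-time algorithm has explicit circuits of polynomial size. So there is an absolute constant $c$ such that a piece costs at most $D_{i+2}^c$ gates, including the work of expanding back. The number of pieces in step $i$ is at most $|E_0|/(D_0\cdots D_i)$. Both bounds also hold for the final call, with $i=L$. The total is at most
\[
|E_0|\sum_{i\ge0}\frac{D_{i+2}^c}{D_0\cdots D_i} .
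\]
The logarithm of the numerator grows as $i^4$ and that of the denominator grows as $i^5$. So the series converges, and the size is $O(n)$.
\end{proof}

\section{Data-Oblivious List Decoding}

We now apply the AEL construction~\cite{AEL95} to the graph of Theorem~\ref{thm:reg}, and decode it by the method of~\cite{ST25,JS25}. Fix $R,\epsilon>0$ with $R+\epsilon<1$, and an integer $\ell\ge1$. Let
\[
R_i=R+i\epsilon/4\quad(i=1,2,3),\qquad s=\lceil4\ell/\epsilon\rceil .
\]

\paragraph{The Code.}
The \emph{outer code} is that of Corollary~\ref{cor:outer}, with rate at least $1-\epsilon/4$. Let $\delta$ be the fraction of errors that it corrects. Choose $\gamma$ so that
\begin{equation}\label{eq:gamma}
\gamma\le\frac{\delta\epsilon}{8s\ell}\qquad\text{and}\qquad\frac{16\gamma^2}{\epsilon^2}<\frac{\delta}{s^s} .
\end{equation}
Let $(A,B,E)$ be the graph of Theorem~\ref{thm:reg}, and write $D=D_0$.

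The number of \emph{coincidences} among $p$ words of length $D$ is the sum, over all positions, of $p$ minus the number of distinct symbols in that position. We use the following \emph{inner code}. It has constant size, so it can be found by exhaustive search. Its existence is proved in Appendix~\ref{app:inner}.

\begin{lemma}\label{lem:inner}
Let $q$ be a power of two with $q^{\epsilon/4}\ge32s$. For every $D\ge1$ there is a code in $[q]^D$ with $2^b$ words, where $b=\lceil R_1D\log q\rceil$, such that any $p$ distinct codewords, $2\le p\le s$, have fewer than $(p-1)R_2D$ coincidences.
\end{lemma}

To encode a message, apply the outer code of length $b|A|$ and give $b$ bits of the result to each $u\in A$. Vertex $u$ encodes its bits with the inner code and writes one symbol on each of its $D$ edges. The symbol of the final codeword at $v\in B$ is the tuple of symbols on the edges at $v$. The rate is at least $(1-\epsilon/4)R_1\ge R$, the alphabet has constant size, and the encoder has size $O(n)$.

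\paragraph{The Decoder.}
We are given a list of $\ell$ symbols for each $v\in B$. This induces a list of $\ell$ inner symbols on each edge. The circuit performs four steps.
\begin{enumerate}
\item Each $u\in A$ finds the inner codewords that agree with the edge lists on at least $R_3D$ of its edges. There are fewer than $s$ of them, since $s$ such words would have at least $sR_3D-\ell D\ge sR_2D$ coincidences. Add arbitrary inner codewords to get exactly $s$ \emph{candidates} at $u$.
\item For $i\in[s]$ and $j\in[\ell]$, let $F_{ij}$ be the set of edges $(u,v)$ on which the $i$th candidate at $u$ differs from the $j$th entry of the list at $v$. Apply Theorem~\ref{thm:reg} to each $F_{ij}$. The \emph{class} of $u$ is the tuple of the $s\ell$ labels that it receives.
\item For each function $\chi$ from classes to $[s]$, let every $u$ select its candidate number $\chi(\text{class of }u)$. Convert the selected candidates to bits and run the outer decoder.
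\item Encode each message so obtained, and keep it if its codeword agrees with the lists in at least $(R+\epsilon)n$ positions. Remove duplicates.
\end{enumerate}
There are only constantly many functions $\chi$, and $n$ bits can be counted with $O(n)$ gates. So the circuit has size $O(n)$.

\begin{lemma}\label{lem:found}
Every codeword that agrees with the lists in at least $(R+\epsilon)n$ positions is found.
\end{lemma}
\begin{proof}
Fix such a codeword. Let $S$ be its set of agreeing positions, and partition $S$ into $S_1,\ldots,S_\ell$ according to the first list entry that matches. Call $u\in A$ \emph{good} if at least $R_3D$ of its edges end in $S$. By~\eqref{eq:sample} and~\eqref{eq:gamma}, at most a $16\gamma^2/\epsilon^2\le\delta/2$ fraction of $A$ is not good.

Let
\[
x_i(u)=\sum_{j=1}^{\ell}\deg_{F_{ij}}(u,S_j) .
\]
This is the fraction of the edges at $u$ that end in $S$ and on which candidate $i$ differs from our codeword. At a good vertex the true inner codeword is a candidate, and its value of $x_i(u)$ is 0. Any other inner codeword agrees with the true one in fewer than $R_2D$ positions, so its value is more than $R_3-R_2=\epsilon/4$.

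By Theorem~\ref{thm:reg}, there are functions $m_i$, depending only on the class, with $\E|x_i-m_i|\le\ell\gamma$. Let $\chi$ choose for each class an index that minimizes $m_i$. If $\chi$ selects a wrong candidate at a good vertex $u$, then
\[
\sum_{i=1}^s|x_i(u)-m_i(u)|>\epsilon/4 .
\]
By Markov's inequality, this holds for at most a $4s\ell\gamma/\epsilon\le\delta/2$ fraction of $A$. So for this $\chi$ at most a $\delta$ fraction of the bits given to the outer decoder are wrong, and the decoder returns our message.
\end{proof}

When $\ell=1$, fewer than $s=\lceil4/\epsilon\rceil$ codewords can pass the test in the last step. This is the phenomenon discovered in~\cite{JMST25}. Our graph is unbalanced, so we give a proof in Appendix~\ref{app:inner}. We have now established our main result.

\begin{theorem}\label{thm:main}
Let $R,\epsilon>0$ with $R+\epsilon<1$, and let $\ell\ge1$. There is an alphabet $\Sigma$ such that, for every sufficiently large power of two $n$, there is an explicit code in $\Sigma^n$ of rate at least $R$, with the following explicit deterministic circuits of size $O(n)$:
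\begin{itemize}
\item an encoder;
\item a decoder that, given a list of $\ell$ symbols for each position, outputs exactly those messages whose codewords agree with the lists in at least $(R+\epsilon)n$ positions.
\end{itemize}
The number of such messages is bounded by a constant. For $\ell=1$ it is at most $4/\epsilon$.
\end{theorem}

Concatenation, as in~\cite{GR08}, gives binary codes.

\begin{corollary}\label{cor:binary}
Let $0<\rho<\tau<1/2$. For every rate below $(1-h_2(\tau))(1-\rho/\tau)$, there is an explicit infinite family of binary codes of at least that rate that can be encoded, and list decoded from a $\rho$ fraction of errors, by circuits of linear size.
\end{corollary}
\begin{proof}
Choose $r<1-h_2(\tau)$ and $R<1-\rho/\tau$ so that $rR$ is at least the desired rate. By the standard random coding bound there is an $\ell$ such that, for every large message length, some binary code of rate at least $r$ has at most $\ell$ words in each ball of relative radius $\tau$. Apply Theorem~\ref{thm:main} with this $\ell$ and with $R+\epsilon=1-\rho/\tau$. We may take $\Sigma$ as large as we need by increasing $q$. Encode each symbol with the binary code.

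To decode, list decode each block to radius $\tau$. At most a $\rho/\tau$ fraction of the blocks have more errors than this, so Theorem~\ref{thm:main} applies to the resulting lists.
\end{proof}

\section{Conclusion}

We have shown that list decoding up to capacity needs only a constant number of gates per symbol, with no randomness and no data-dependent memory access. Our constants, including the alphabet size, are far too large for practical use, and we have not tried to keep the depth small. We leave open whether linear size and logarithmic depth can be achieved together for list decoding. It is also open whether regularity partitions have linear-size circuits on every sufficiently good expander, rather than on one designed for the purpose.

\appendix

\section{From a Sketch to a Code}\label{app:outer}

Here we prove Corollary~\ref{cor:outer}. We use Spielman's recursion~\cite{Spi96}, with the expander encoding of Alon {\it et al.}~\cite{ABNNR92} to reduce errors.

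\begin{lemma}\label{lem:half}
There is a $\delta_1>0$ such that, for every $k$, there is an explicit code $C_k$ from $16^k$ bits to $2\cdot16^k$ bits that can be encoded, and decoded from $\delta_116^k$ errors, by circuits of size $O(16^k)$.
\end{lemma}
\begin{proof}
Let $\Gamma'$ be the list of maps $h_2h_1$ for $j=11$, and let $d'$ be its length. By Lemma~\ref{lem:mix} it defines a $(1/16)$-expander on every $X_m$. Let $p=d'/2$, so that the Hadamard code on $2d'$ bits has length $16^p$. Take $\sigma$ and $\delta$ from Theorem~\ref{thm:sketch} with $\beta=16^{-p}$, and let $\delta_1=\min(\delta,16^{-p})$.

For $k<p$ there are no errors to correct, and we pad the message with zeros. For $k\ge p$, pad $\sigma(x)$ to $16^{k-p}$ bits and let $y=C_{k-p}(\sigma(x))$. View $y$ as a pair of bits $y_v$ for each $v\in X_{k-p}$. The codeword $C_k(x)$ consists of $x$ followed by one block for each $v$, namely the Hadamard encoding of $(y_{gv})_{g\in\Gamma'}$.

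To decode, first decode each block to the nearest Hadamard codeword. A block is decoded correctly if less than a quarter of its bits are wrong, so at most a $4\delta_1\le1/4$ fraction of the blocks fail. Recover each pair $y_v$ by a majority vote among its $d'$ copies. By~\eqref{eq:sample} with $\tau=1/4$, at most a $\delta_1/4$ fraction of the pairs are wrong. That is fewer than $\delta_116^{k-p}$ bits, so a recursive call returns $\sigma(x)$.

If the first half was received as $x+e$, we compute $\sigma(e)=\sigma(x+e)+\sigma(x)$ and recover $e$ by Theorem~\ref{thm:sketch}. The costs of the levels form a geometric sum.
\end{proof}

For the corollary, let the message $x$ have $n=\lceil(1-\epsilon)N\rceil$ bits, and take $\sigma$ and $\delta$ from Theorem~\ref{thm:sketch} with $\beta=\epsilon/64$. Pad $\sigma(x)$ to a length $16^k$ between $\beta n$ and $16\beta n$. The codeword is $x$ followed by $C_k(\sigma(x))$. For large $N$ it has at most $N$ bits, and we pad it to exactly $N$. Given at most $\min(\delta,\delta_1\beta)\,n=\Omega(N)$ errors, we decode $\sigma(x)$ and then correct $x$ as above.

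\section{The Inner Code and the List Size}\label{app:inner}

We begin with the existence of the inner code.

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
Choose $2^{b+1}\le4q^{R_1D}$ words independently at random. Fix $p\le s$ of them and reveal them in order. Each of the $(p-1)D$ symbols after the first word repeats an earlier symbol in its position with conditional probability at most $s/q$. The number of coincidences is the number of such repeats. So the probability of at least $(p-1)R_2D$ coincidences is at most
\[
2^{(p-1)D}(s/q)^{(p-1)R_2D}\le(2s\,q^{-R_2})^{(p-1)D} .
\]
The expected number of offending tuples is therefore at most
\[
2^{b+1}\sum_{p\ge2}\Bigl(4\,(2s\,q^{-\epsilon/4})^D\Bigr)^{p-1}\le2^{b+1}\sum_{p\ge2}4^{-(p-1)}<2^b .
\]
For some outcome, deleting one word from each offending tuple leaves at least $2^b$ words. They are distinct, because two equal words form an offending pair.
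\end{proof}

The next lemma completes the proof of Theorem~\ref{thm:main}. The argument passes from the inner code to the whole code as in~\cite{JMST25}. It uses the minimal subset device known from work on Reed--Solomon codes (e.g., see~\cite{AGL24}).

\begin{lemma}
Let $\ell=1$. Fewer than $s=\lceil4/\epsilon\rceil$ codewords agree with any received word in at least $(R+\epsilon)n$ positions.
\end{lemma}
\begin{proof}
Suppose that there are $s$ such codewords, indexed by $[s]$. For $v\in B$, let $J_v\subseteq[s]$ consist of those that agree with the received word at $v$. For $J\subseteq[s]$, let
\[
w(J)=\E_v\max(|J\cap J_v|-1,\,0) .
\]
Then $w([s])\ge s(R+\epsilon)-1\ge(s-1)R_3$. Let $J$ be a minimal set with $|J|\ge2$ and $w(J)\ge(|J|-1)R_3$. Every nonempty proper subset $T$ of $J$ has $w(T)\le(|T|-1)R_3$.

Each $u\in A$ partitions $J$ according to equality of the inner codewords at $u$. Two distinct outer codewords differ at more than a $\delta$ fraction of the vertices of $A$. So some partition $\mathcal T$, with $p\ge2$ parts, occurs at more than a $\delta/s^s$ fraction of them. Let $f(v)$ be one less than the number of parts that meet $J_v$, or 0 if none does. Then $0\le f\le p-1$, and
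\[
\E f=w(J)-\sum_{T\in\mathcal T}w(T)\ge(p-1)R_3 .
\]
By~\eqref{eq:sample} and~\eqref{eq:gamma}, the average of $f$ over the neighbors of $u$ is below $(p-1)R_2$ for less than a $\delta/s^s$ fraction of the vertices $u$. Hence some $u$ has partition $\mathcal T$ and average at least $(p-1)R_2$.

Consider the $p$ distinct inner codewords at this $u$. On an edge $(u,v)$, those whose parts meet $J_v$ all carry the received symbol, so the edge contributes at least $f(v)$ coincidences. The total is at least $(p-1)R_2D$, which contradicts Lemma~\ref{lem:inner}.
\end{proof}

\end{document}
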